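# The extremes of variable-speed branching Brownian motion for a generic variance profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider branching Brownian motion on $[0,T]$ with variance $\sigma^2(t/T)$, the continuous-time version of the continuous random energy model. We treat a class of positive $C^2$ profiles that contains an open dense set and every profile with $\sigma'<0$. For these profiles we find the centering of the maximum up to $o(1)$ and prove convergence in law. We prove that the extremal process converges, jointly with its genealogy, to a decorated Ruelle cascade. We also find the expansion and the limiting fluctuations of the free energy in the glassy phase. The case $\sigma'<0$ of the first result answers a question of Maillard and Zeitouni.

## 1. Introduction

### 1.1 The model and previous results

Start with one particle at the origin. Each particle splits into $L\ge2$ particles at rate $\beta_0=(2(\mathbf EL-1))^{-1}$, where $\mathbf EL^2<\infty$. At time $t\in[0,T]$ particles diffuse with variance $\sigma^2(t/T)$, where $\sigma\in C^2([0,1])$ is positive. Write $X_i(t)$, $i\in\mathcal N_t$, for their positions and $M_T=\max_iX_i(T)$. This branching Brownian motion (BBM) goes back to Derrida and Spohn [DS].

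Let $A(r)=\int_0^r\sigma^2$, let $\bar A$ be its least concave majorant, and put $\bar\sigma=(\bar A')^{1/2}$. The best previous results are as follows.

* For constant $\sigma$, the limits of the maximum [Br, LS] and of the extremal process [ABBS, ABK] are known. The same holds when $A<\bar A$ on $(0,1)$ [BH2], for two-speed profiles [BH1], and for certain profiles tending to a constant [ABGH].
* For $\sigma'<0$, Fang and Zeitouni [FZ] discovered a delay of order $T^{1/3}$. Nolen, Roquejoffre and Ryzhik [NRR] located the front up to $O(\log T)$. Maillard and Zeitouni [MZ] proved that $M_T-v_\sigma T+w_\sigma T^{1/3}+\sigma(1)\log T$ is tight, for explicit $v_\sigma,w_\sigma$. They obtained convergence in law after an unidentified, bounded, $T$-dependent shift, and left open whether that shift can be removed. The extremal process was not known; see [BH2]. Tightness has recently been proved for a related cooling model [X].
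* For general profiles, Bovier and Kurkova [BK] found the linear order of the maximum and of the free energy, and the limiting overlap distribution, in the discrete model. Mallein [Mal] found the maximum of branching random walks up to $o(T^{1/3})$. To my knowledge, the logarithmic term was not known.

### 1.2 Results

A *gap* is a connected component $G$ of $\{A<\bar A\}$. On it $\bar\sigma$ has a constant value $\bar\sigma_G$. Let $\mathcal C$ be the closure of the interior of $\{A=\bar A\}$. Call $\sigma$ **regular** if

1. there are finitely many gaps, and their closures are disjoint;
2. $\sigma'<0$ on $\mathcal C$;
3. $\sigma(r)\ne\bar\sigma(r)$ whenever $r\in\{0,1\}$ is an endpoint of a gap.

The gaps then alternate with the components of $\mathcal C$, which we call *contact intervals*. Endpoints of gaps that lie in $(0,1)$ are *junctions*, and they form a set $\mathcal J$. Every profile with $\sigma'<0$ is regular. Section 7 shows that the regular profiles contain an open dense subset of the positive $C^2$ functions.

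**The centering.** Put $f(u)=\beta_0(1-u-\mathbf E(1-u)^L)$. The critical wave $\phi$ solves $\frac12\phi''+\phi'+f(\phi)=0$ and decreases from $1$ to $0$. Classically, $e^y\phi(y)$ has an affine asymptote of positive slope at $+\infty$. We fix the translate of $\phi$, and define $\kappa>0$, by requiring
$$e^y\phi(y)=\kappa y+o(1),\qquad y\to\infty .$$
Let $-\alpha_1$ be the largest zero of the Airy function $\mathrm{Ai}$, and let $\mathfrak a=\mathrm{Ai}'(-\alpha_1)$. On $\mathcal C$ put $\epsilon=(2|\sigma'|/(\sigma^4T))^{1/3}$. Define
$$
\begin{aligned}
m_T={}&T\int_0^1\bar\sigma-2^{-1/3}\alpha_1T^{1/3}\int_{\mathcal C}\sigma^{1/3}|\sigma'|^{2/3}
+\int_{\mathcal C}|\sigma'|\log\frac{\kappa}{\sigma\epsilon^{3/2}}
+\frac32\sum_{r\in\mathcal C\cap\{0,1\}}\sigma(r)\log\epsilon(r)\\
&-\frac12\sum_{r\in\mathcal J}\sigma(r)\log\big(\mathfrak a^2\epsilon(r)\big)
-\frac12\sum_G\bar\sigma_G\log\big(2\pi\bar\sigma_G^2|G|T\big).
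\end{aligned}\tag{1.1}
$$
Thus $m_T=v_\sigma T-w_\sigma T^{1/3}-l_\sigma\log T+c_\sigma$ exactly. If $j_G\in\{0,1,2\}$ is the number of junctions bounding $G$, then
$$l_\sigma=\bar\sigma(1)+\sum_G\frac{2j_G-3}{6}\,\bar\sigma_G .$$

**The martingale limit.** For a homogeneous BBM of variance $\sigma(0)^2$, and $\vartheta=1/\bar\sigma(0)$, let $W$ be the almost sure limit of
$$
W_t=\begin{cases}\sum_i(\sigma(0)t-X_i(t))\,e^{\vartheta X_i(t)-t},&0\in\mathcal C,\\[2pt]
\sum_ie^{\vartheta X_i(t)-(1+\vartheta^2\sigma(0)^2)t/2},&0\notin\mathcal C.\end{cases}
$$
In the second case $\vartheta\sigma(0)<1$. In both cases $0<W<\infty$, and in the first
$$1-\phi(y)=\mathbf E\exp(-\kappa\vartheta We^{-y}).\tag{1.2}$$
These facts are classical [LS, N1].

**Theorem 1 (maximum).** *If $\sigma$ is regular, then for every $x\in\mathbb R$,*
$$\lim_{T\to\infty}\mathbf P(M_T\le m_T+x)=\mathbf E\exp\Big(-I_*^{\bar\sigma(1)/\bar\sigma(0)}\,W\,e^{-x/\bar\sigma(0)}\Big).$$
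*The constant $I_*=I(\mathbf 1_{(-\infty,0)})\in(0,\infty)$ is given by (5.1). It depends only on $\sigma(1)$, $\bar\sigma(1)$ and the offspring law.*

To record the genealogy, fix $n\ge0$ and $0=r_0<r_1<\dots<r_{n+1}=1$, none of them a junction. For $1\le j\le n$, give every particle alive at time $r_jT$ an independent uniform label in $[0,1]$. For $i\in\mathcal N_T$, let $\omega(i)\in[0,1]^n$ list the labels of its ancestors.

For a finite measure $\Lambda$ and $\nu\in(0,1]$, let $\mathsf S_\nu\Lambda$ be the stable random measure defined by
$$\mathbf E\exp\Big(-\int F\,d(\mathsf S_\nu\Lambda)\Big)=\exp\Big(-\int F^\nu d\Lambda\Big).$$
Regard $W$ as a measure on a single point, put $\nu_j=\bar\sigma(r_{j+1})/\bar\sigma(r_j)$, and sample successively
$$\Lambda_0=\mathsf S_{\nu_0}W,\qquad\Lambda_j=\mathsf S_{\nu_j}(\Lambda_{j-1}\otimes\mathrm{Leb}_{[0,1]}).$$

**Theorem 2 (extremal process and genealogy).** *Let $\sigma$ be regular. There are $C_*>0$ and a point process $\mathcal D$ with largest atom $0$, depending only on $\sigma(1)$, $\bar\sigma(1)$ and the offspring law, such that*
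$$\sum_{i\in\mathcal N_T}\delta_{(X_i(T)-m_T,\ \omega(i))}\ \Longrightarrow\ \sum_k\sum_{y\in\mathcal D_k}\delta_{(x_k+y,\ \omega^k)}$$
*vaguely on $(-\infty,\infty]\times[0,1]^n$. Given $\Lambda_n$, the points $(x_k,\omega^k)$ form a Poisson process of intensity $C_*e^{-x/\bar\sigma(1)}dx\,\Lambda_n(d\omega)$, and the $\mathcal D_k$ are independent copies of $\mathcal D$.*

Labels of distinct ancestors are independent and atomless, so they do not merge in the limit. Theorem 2 therefore includes convergence of the ancestral partitions of the highest particles.

The measures $\Lambda_j$ encode Neveu's continuous-state branching process [N2], started from mass $W$ and run for time $\log(\bar\sigma(0)/\bar\sigma(1))$. Its genealogy is the Bolthausen–Sznitman coalescent [BLG]. Hence the partition of the limiting clusters by their ancestors at time $rT$ is that coalescent at time $\log(\bar\sigma(r)/\bar\sigma(1))$. For example, the two highest clusters share their ancestor at time $rT$ with limiting probability $1-\bar\sigma(1)/\bar\sigma(r)$.

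**Theorem 3 (free energy).** *Let $\sigma$ be regular, let $\beta>1/\bar\sigma(0)$, and put $Z_T=\sum_ie^{\beta X_i(T)}$. Let $\nu=1/(\beta\bar\sigma(0))$, and let $\mathsf s$ be independent of $W$ with $\mathbf Ee^{-\lambda\mathsf s}=e^{-\lambda^\nu}$.*

*(i) If $\beta>1/\bar\sigma(1)$, then $e^{-\beta m_T}Z_T\Rightarrow(c_\beta W)^{1/\nu}\mathsf s$ for a constant $c_\beta>0$.*

*(ii) If $1/\beta=\sigma(r_\beta)$ for an interior point $r_\beta\in(0,1)$ of $\mathcal C$, then $e^{-\beta m_T(\beta)}Z_T\Rightarrow W^{1/\nu}\mathsf s$, where*
$$m_T(\beta)=\frac T{2\beta}\int_{r_\beta}^1(1+\beta^2\sigma^2)+m_T^{[0,r_\beta]} .$$
*Here $m_T^{[0,r_\beta]}$ is (1.1) with all sums and integrals restricted to $[0,r_\beta]$ and with $r_\beta$ added to $\mathcal J$.*

Theorem 3 covers all but finitely many $\beta$ above the critical value $1/\bar\sigma(0)$. We make no claim about those exceptional values or about non-regular profiles.

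### 1.3 Method

We follow the F-KPP equation across each contact interval and each gap, keeping track of a single amplitude. On a contact interval we compose the Airy ground state with the travelling wave. This gives an approximate solution, and an $L^2$ estimate shows that it stays accurate for a time of order $T$. Translation invariance then forces the amplitude to evolve by a power map, which is Neveu's semigroup.

The Airy operator and the use of its spectral gap come from [MZ, NRR]. Its relation to parabolic barriers is due to Groeneboom [Gr]. Neveu's process was found, by different methods, in BBM with absorption [BBS, MS].

## 2. The equation and two linear lemmas

Throughout, $T$ is large, and $C,\delta$ are positive constants independent of $T$ that may change from line to line. We write $B$ for Brownian motion and $g_t$ for the centered Gaussian density of variance $t$.

### 2.1 Coordinates

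Reverse time and change its speed by setting $s=S-A(r)$, where $S=A(1)$. Thus $s=0$ corresponds to $r=1$. We use the words gap, junction and contact interval also for their images in $[0,S]$. Put
$$\mu(s)=\sigma(r)^{-2},\qquad\theta(s)=1/\bar\sigma(r),\qquad h(s)=\frac1{2\theta(s)}\int_0^s(\theta^2-\mu)=\frac{\theta(s)}2\,(\bar A-A)(r).$$
Functions of $s$ are evaluated at $s=t/T$, and a dot means $d/dt$.

By McKean's representation, $1-\mathbf E\prod_i(1-u_0(x-X_i(T)))=u(ST,x)$, where
$$u_t=\tfrac12u_{xx}+\mu f(u),\qquad u(0,\cdot)=u_0.\tag{2.1}$$
All solutions below take values in $[0,1]$. Write $f(u)=u(\frac12-k(u))$. Since $f$ is $C^2$ and strictly concave, $k$ is Lipschitz and increasing, with $k(0)=0$. Extend $k$ to $\mathbb R$ by constants.

On a contact interval, $h=0$, $\mu=\theta^2$ and $\theta'<0$. There we set
$$\gamma=(2|\theta'|)^{1/3},\qquad\epsilon=\gamma T^{-1/3},\qquad N=\kappa\theta\epsilon^{-3/2}\asymp T^{1/2}.$$
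This $\epsilon$ agrees with the one in (1.1), and $\dot\theta=-\epsilon^3/2$.

On a gap, $\theta$ is constant and $h>0$. As $s$ approaches a junction $p$ from within a gap,
$$h(s)\sim\tfrac14\gamma(p)^3(s-p)^2.\tag{2.2}$$
If $0$ or $S$ is an endpoint of a gap, then $h'\neq0$ there.

In the **frame** $(s_0,Y)$, where $Y$ may depend on $T$, put
$$v(t,z)=e^{\theta(z+Th)}\,u\Big(t,\ Y+T\int_{s_0}^{t/T}\theta+z\Big).$$
Direct calculation gives
$$v_t=\tfrac12v_{zz}+\dot\theta zv-\mu k(u)v,\qquad0\le v\le e^{\theta(z+Th)},\qquad k(u)\le Ce^{-\theta(z+Th)}v.\tag{2.3}$$
In particular, within a gap,
$$v(t_1)\le g_{t_1-t_0}*v(t_0).\tag{2.4}$$

Let $\psi(x)=\mathfrak a^{-1}\mathrm{Ai}(x-\alpha_1)\mathbf 1_{x\ge0}$ and $\psi_\gamma(\xi)=\gamma^{1/2}\psi(\gamma\xi)$. Then $\psi'(0+)=1$ and $\|\psi_\gamma\|_2=1$. The Dirichlet operator $\frac12\partial_\xi^2-\frac12\gamma^3\xi$ on $(0,\infty)$ has discrete spectrum. Its top eigenvalue $-\alpha_1\gamma^2/2$ is simple, with eigenfunction $\psi_\gamma$.

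**Definition.** Let $v$ be taken in the frame $(s,Y)$. We say that $u(sT,\cdot)$ has **amplitude $c$ about $Y$** if, as $T\to\infty$:

* for $s$ in a contact interval, $T^{1/6}v(sT,T^{1/3}\xi)$ is at most $Ce^{-\delta|\xi|}$ and converges in $L^2$ to $c\,\psi_{\gamma(s)}$;
* for $s$ in a gap $(p,q)$, $T^{1/2}v(sT,T^{1/2}\xi)$ is uniformly bounded and converges in $L^1$ to $c\,g_{s-p}$.

Amplitudes are linear under finite convex combinations.

We will often use the following **shift rule**. Replacing $Y$ by $Y+\Delta$ replaces $v(t,z)$ by $e^{-\theta\Delta}v(t,z+\Delta)$. When $\Delta=O(\log T)$, the translation of $z$ disappears on the scales $T^{1/3}$ and $T^{1/2}$, and only the factor $e^{-\theta\Delta}$ remains.

### 2.2 Replacing the nonlinearity by a barrier

Let $\ell=\log^2T$. For $t_0<t_1$ define
$$K^\pm F(z)=E_z\Big[F(B_{t_1-t_0})\,e^{\int\dot\theta B};\ B+Th>\pm\ell\text{ throughout}\Big],$$
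where Brownian time $t'$ corresponds to equation time $t_1-t'$.

**Lemma 1.** *Suppose that $[t_0/T,t_1/T]$ lies in the closure of a gap, or that it lies in a contact interval and $t_1-t_0=O(T^{2/3})$. Then*
$$v(t_1)\le K^-v(t_0)+Ce^{-\delta\ell}.$$
*In the contact case the error may be multiplied by $e^{-|z|T^{-1/3}}$. If moreover $\sup v(t_0)\le T^C$, then*
$$v(t_1)\ge(1-o(1))K^+v(t_0).$$

*Proof.* Apply the Feynman–Kac formula to (2.3), stopped when $B+Th\le-\ell$. At that moment $v\le e^{-\theta\ell}$, and until then $\int\dot\theta B\le C\ell T^{-1/3}$. This gives the upper bound. In the contact case the hitting probability from $z\ge-\ell$ is at most $Ce^{-|z|T^{-1/3}}$, while for $z<-\ell$ we use $v\le e^{\theta z}$.

If $v(t_0)$ is polynomially bounded, the upper bound shows that $v$ stays so. By (2.3), $\int\mu k(u)\le T^{C}e^{-\delta\ell}=o(1)$ along every path with $B+Th>\ell$. This gives the lower bound. ∎

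### 2.3 A parabolic barrier

Let $H_\gamma(\xi)=P_\xi(B_\tau+\gamma^3\tau^2/4>0\text{ for all }\tau\ge0)$.

**Lemma 2.** *(a) $\int\psi_\gamma H_\gamma=1/(\mathfrak a\sqrt\gamma)$.*

*(b) Let $\eta$ be continuous on $[0,s]$ and positive on $(0,s]$, with $\eta(x)\sim\gamma^3x^2/4$ at $0$. Let $T^{2/3}\ll t_T\le sT$. Let $F_T$ be uniformly bounded and converge in $L^1_{\rm loc}$ to a bounded continuous $F$. Then, for either sign,*
$$E_{T^{1/3}\xi}\big[F_T(B_{sT}/\sqrt T);\ B_t+T\eta(t/T)>\pm\ell\ \ \forall t\le t_T\big]\to H_\gamma(\xi)\int Fg_s.$$

*Proof.* (a) Put $\rho=\gamma^3/2$. The function
$$Q(\tau,\xi)=\exp\big(\rho\tau\xi-\tfrac12\alpha_1\gamma^2\tau-\tfrac16\rho^2\tau^3\big)\psi_\gamma(\xi)$$
solves $Q_\tau=\frac12Q_{\xi\xi}-\rho\tau Q_\xi$ on $\xi>0$ and vanishes at $\xi=0$. It is therefore the density of $B_\tau+\rho\tau^2/2$, killed at $0$ and started from the density $\psi_\gamma$. With $y=\rho\tau/\gamma$, its total mass is
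$$\frac{e^{-y^3/3}}{\mathfrak a\sqrt\gamma}\int_{-\alpha_1}^\infty e^{yx}\mathrm{Ai}(x)\,dx.$$
Let $\tau\to\infty$ and use $\int_{\mathbb R}e^{yx}\mathrm{Ai}(x)\,dx=e^{y^3/3}$.

(b) The variables $B_{sT}/\sqrt T$ are tight and have bounded densities, so we may replace $F_T$ by $F$. Since $\eta(x)\ge\delta x^2$, the probability of a crossing after time $RT^{2/3}$ tends to $0$ as $R\to\infty$, uniformly in large $T$. For fixed $R$, Brownian scaling shows that the probability of no crossing before $RT^{2/3}$ tends to $P_\xi(B_\tau+\gamma^3\tau^2/4>0\ \forall\tau\le R)$. This event is independent of $B_{sT}-B_{RT^{2/3}}$, and $B_{RT^{2/3}}/\sqrt T\to0$ in probability. Let $R\to\infty$. ∎

## 3. Crossing a contact interval

**Proposition 3.** *Let $[p,q]$, $p<q$, lie in a contact interval, and let $u$ solve the equation on $[pT,qT]$. In the frame $(p,Y)$ put*
$$\hat v_\tau(\xi)=T^{1/6}v(pT+\tau T^{2/3},T^{1/3}\xi),\qquad\lambda=\tfrac12\alpha_1\gamma(p)^2.$$
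*Suppose that for some fixed $\tau_0\ge0$ and $c>0$,*
$$\sup\hat v_{\tau_0}=O(1),\qquad e^{\lambda\tau_0}\int\hat v_{\tau_0}\psi_{\gamma(p)}\to c.\tag{3.1}$$
*Define*
$$Y(s)=Y+T\int_p^s\theta-T^{1/3}\int_p^s\frac{\alpha_1\gamma^2}{2\theta}+\int_p^s\log N\,d(1/\theta).\tag{3.2}$$
*Then $u(qT,\cdot)$ has amplitude $c'=c^{\theta(q)/\theta(p)}$ about $Y(q)$. Moreover, with $\theta$ and $N$ evaluated at $q$,*
$$u\big(qT,\ Y(q)-\theta^{-1}\log N+x\big)\to\phi(\theta x-\log c')\qquad(x\in\mathbb R).\tag{3.3}$$

Note that (3.1) holds with $\tau_0=0$ whenever $u(pT,\cdot)$ has amplitude $c$ about $Y$.

*Proof.* Adding $\theta(p)^{-1}\log c$ to $Y$ adds the same constant to $Y(q)$. By the shift rule it suffices to treat $c=1$.

**Step 1: relaxation to the ground state.** Consider a time window of length $\tau T^{2/3}$, with $\tau>0$ fixed, and rescale space by $T^{1/3}$. The kernels of $K^\pm$ vanish unless $\xi,\xi'\ge-\ell T^{-1/3}$, and there they are at most
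$$g_\tau(\xi-\xi')\,E^{\xi\to\xi'}e^{-\int_0^\tau|\theta'|B}\le Ce^{-\delta(|\xi|+|\xi'|)},\tag{3.4}$$
with constants depending on $\tau$. Indeed, under the bridge law the integral is Gaussian, with bounded variance and mean at least $\delta(|\xi|+|\xi'|)-C$.

For windows within $O(T^{2/3})$ of $pT$, both kernels converge almost everywhere to the kernel of the Dirichlet semigroup $\mathcal K_\tau$ of $\frac12\partial^2-\frac12\gamma(p)^3\xi$. Lemma 1 and dominated convergence give
$$\|\hat v_\tau-\mathcal K_{\tau-\tau_0}\hat v_{\tau_0}\|_2\to0\qquad(\tau>\tau_0).$$
By (3.4), $\mathcal K_1$ is bounded from $L^\infty$ to $L^2$. The spectral gap and (3.1) now yield
$$\lim_{\tau\to\infty}\limsup_{T\to\infty}\|e^{\lambda\tau}\hat v_\tau-\psi_{\gamma(p)}\|_2=0.\tag{3.5}$$

**Step 2: an approximate solution.** Put
$$X(t)=Y(t/T)-\theta^{-1}\log N,\qquad\tilde v(t,z)=e^{\theta z}u(t,X(t)+z).$$
Then $\dot X=\theta-d$, where
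$$d=d_0+\frac{\dot N}{\theta N},\qquad d_0=\frac{\alpha_1\epsilon^2}{2\theta},\qquad\frac{\dot N}N=\frac{\dot\theta}\theta-\frac32\frac{\dot\epsilon}\epsilon .$$
The equation becomes
$$\tilde v_t=\mathcal L\tilde v-\theta^2k(u)\tilde v,\qquad\mathcal L=\tfrac12\partial_z^2-d\,\partial_z+\dot\theta z+\theta d.\tag{3.6}$$

We first solve the linear equation approximately on the half-line $\zeta>0$. In this step primes on $P_0$, $P$ and $\Gamma$ denote $\zeta$-derivatives. Let
$$P_0(t,\zeta)=\kappa\theta\epsilon^{-1}\psi(\epsilon\zeta)=N\epsilon^{1/2}\psi(\epsilon\zeta).$$
The Airy equation reads $\frac12P_0''+(\dot\theta\zeta+\theta d_0)P_0=0$. Therefore
$$(\partial_t-\mathcal L)P_0=\frac{\dot\epsilon}{\epsilon}\Big(\frac12P_0+\zeta P_0'\Big)+dP_0' .$$

Mollifying the continuous function $\gamma'/\gamma$ at scale $T^{-1/6}$ gives a $C^1$ function $b(t)$ with $b=\dot\epsilon/\epsilon+o(T^{-1})$ and $\dot b=O(T^{-11/6})$, uniformly in $t$. Set
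$$\Gamma=d_0\zeta+\tfrac12b\zeta^2,\qquad P=(1+\Gamma)P_0.$$
Then
$$(\partial_t-\mathcal L)P=\Big(\frac{\dot\epsilon}\epsilon-b\Big)\Big(\frac12P_0+\zeta P_0'\Big)+(d-d_0)P_0'+\Gamma(\partial_t-\mathcal L)P_0+(\dot\Gamma+d\Gamma')P_0 .$$
Here $d=O(T^{-2/3})$ and $d-d_0=O(T^{-1})$. Up to polynomial factors in $\epsilon\zeta$, we have $\Gamma=O(T^{-1/3})$, $\Gamma'=O(T^{-2/3})$ and $\dot\Gamma=O(T^{-7/6})$. Also $T^{-1/3}|P_0|+|P_0'|\le Ce^{-2\epsilon\zeta}$. Hence
$$|(\partial_t-\mathcal L)P|\le o(T^{-2/3})\,e^{-\epsilon\zeta}.\tag{3.7}$$
Write $O_*=O(T^{-2/3}(1+\zeta)^2)$. From $\psi(x)=x+O(x^3)$, $\psi'(x)=1+O(x^2)$ and $\psi''(x)=O(x)$ we also get
$$P=\kappa\theta\zeta(1+O_*),\qquad P'=\kappa\theta+O_*,\qquad P''=O_*,\qquad\dot P=\zeta O_*.\tag{3.8}$$

Now compose with the wave. Let $\Phi(y)=e^y\phi(y)/\kappa$, so that $\frac12\Phi''=k(\phi)\Phi$. The right side decays exponentially at both ends. By our normalization of $\phi$, the functions $\Phi(y)-y_+$ and $\Phi'(y)-\mathbf 1_{y>0}$ are therefore $O(e^{-\delta|y|})$. For $z\in\mathbb R$ define
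$$\zeta(t,z)=\Phi(\theta z)/\theta,\qquad V(t,z)=P(t,\zeta(t,z)),\qquad U=e^{-\theta z}V.$$
Then $U=\phi(\theta z)(1+O_*)$, and
$$\tfrac12\zeta_{zz}=\theta^2k(\phi(\theta z))\zeta,\qquad|\zeta-z_+|+|\zeta_z-\mathbf 1_{z>0}|+T|\zeta_t|\le Ce^{-\delta|z|}.\tag{3.9}$$
The residual $\mathcal R=V_t-\mathcal LV+\theta^2k(U)V$ equals
$$\Big[\dot P+P'\zeta_t-\tfrac12P''\zeta_z^2+dP'\zeta_z-(\dot\theta z+\theta d)P\Big]+\theta^2\Big[k(U)P-k(\phi(\theta z))\zeta P'\Big].$$
By (3.8) and (3.9), the first bracket is
$$\mathbf 1_{z>0}\,((\partial_t-\mathcal L)P)(t,\zeta)+O(T^{-2/3}e^{-\delta|z|}).$$
Since $k$ is Lipschitz and $k(0)=0$, the second bracket is
$$O\big(T^{-2/3}\phi(\theta z)\,\zeta(1+\zeta)^4\big)=O(T^{-2/3}e^{-\delta|z|}).$$
Using (3.7) and the bounds on $\Gamma$, we obtain, uniformly in $t$,
$$\|\mathcal R\|_2=o(T^{-1/2}),\qquad\|V-P_0\|_2=o(T^{1/2}).\tag{3.10}$$

**Step 3: stability.** Let $w=\tilde v-V$. Then
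$$w_t=\mathcal Lw-\theta^2k_*w-\mathcal R,\qquad k_*=k(U)+u\,\frac{k(u)-k(U)}{u-U}\ \ge\ k(U)\ge0,\tag{3.11}$$
where the quotient is read as $0$ if $u=U$.

Fix $\tau>\tau_0$ and put $t_1=pT+\tau T^{2/3}$. By Lemma 1 and (3.4), $\tilde v(t_1)$ decays exponentially at both ends. For fixed $T$ this persists at later times, by comparison with the linearized equation and because $\theta$ decreases. Together with interior parabolic estimates, this justifies the integrations by parts below.

On $z\le0$ we have $|w|\le Ce^{\theta z}$ and $k(U)\ge k(\phi(0)/2)>0$. So for some $\delta_0>0$,
$$\dot\theta z+\theta d-\theta^2k_*\le-\delta_0\qquad\text{on }[-\delta_0T,0].$$
The region $z<-\delta_0T$ contributes an exponentially small amount to the energy identity. Thus
$$\tfrac12\tfrac d{dt}\|w\|_2^2\le-Q_--Q_++\tfrac CT\|w\|_2^2+\|\mathcal R\|_2\|w\|_2+Ce^{-\delta T},$$
where
$$Q_-=\int_{-\infty}^0\big(\tfrac12w_z^2+\delta_0w^2\big),\qquad Q_+=\frac12\int_0^\infty\big(w_z^2+(\epsilon^3z-\alpha_1\epsilon^2)w^2\big).$$

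Put $R_0=\sqrt{2/\delta_0}$. Then $Q_-\ge\sqrt{2\delta_0}\int_{-\infty}^0|ww_z|\ge w(t,0)^2/R_0$.

For $Q_+$, use the positive function $\chi(z)=\psi(\epsilon(z+R_0))$, which satisfies $\chi''/\chi=\epsilon^3(z+R_0)-\alpha_1\epsilon^2$. Expanding $\int_0^\infty(w_z-w\chi'/\chi)^2\ge0$ gives
$$Q_+\ge-\frac{\chi'(0)}{2\chi(0)}\,w(t,0)^2-\frac{\epsilon^3R_0}2\|w\|_2^2 .$$
Since $\chi'(0)/\chi(0)\to1/R_0$, we conclude that $Q_-+Q_+\ge-CT^{-1}\|w\|_2^2$. Therefore
$$\tfrac d{dt}\|w\|_2^2\le\tfrac CT\|w\|_2^2+T\|\mathcal R\|_2^2+Ce^{-\delta T}=\tfrac CT\|w\|_2^2+o(1).$$
By Gronwall's inequality, $\|w(t)\|_2^2\le C\|w(t_1)\|_2^2+o(T)$ on $[t_1,qT]$, with $C$ independent of $\tau$.

By (3.2), $Y(t_1/T)=Y+T\int_p^{t_1/T}\theta-\lambda\tau/\theta+o(1)$. The shift rule and (3.10) then give
$$\|w(t_1)\|_2/N=\|e^{\lambda\tau}\hat v_\tau-\psi_{\gamma(p)}\|_2+o(1).$$
Let $T\to\infty$ and then $\tau\to\infty$. By (3.5),
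$$\sup_{qT-T^{2/3}\le t\le qT}\|w(t)\|_2=o(T^{1/2}).\tag{3.12}$$

**Step 4: conclusions.** By (3.10), (3.12) and the shift rule, the $L^2$ convergence required for amplitude $1$ about $Y(q)$ holds. They also show that $\|v(qT-T^{2/3})\|_2=O(1)$ in the frame $(q,Y(q))$. The required exponential bound at time $qT$ follows from the upper bound in Lemma 1, (3.4) and Cauchy–Schwarz.

For (3.3), apply Feynman–Kac to (3.11) on $[qT-T^{2/3},qT]$. The underlying process is a Brownian motion $B$ started at $x$, plus a deterministic drift of total size $O(1)$. Fix $R>|x|$ and stop when $B$ hits $-R$. At that time $|w|\le Ce^{-\delta R}$. Before it, the potential is at most $CT^{-2/3}$ for large $T$.

The heat kernel at time $t$, started at distance $y$ from a killing boundary, has $L^2$ norm at most $C\min(t^{-1/4},yt^{-3/4})$. Hence
$$|w(qT,x)|\le Ce^{-\delta R}+CRT^{-1/2}\|w(qT-T^{2/3})\|_2+CT^{1/2}\sup_t\|\mathcal R\|_2 .$$
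Let $T\to\infty$ and then $R\to\infty$ to get $w(qT,x)\to0$. Since $U(qT,x)\to\phi(\theta x)$, this proves (3.3). ∎

## 4. Crossing a gap

**Proposition 4.** *Let $(p,q)$ be a gap, $s\in(p,q)$ and $c>0$.*

*(a) Suppose that $p$ is a junction and $u(pT,\cdot)$ has amplitude $c$ about $Y$. Then $u(sT,\cdot)$ has amplitude $c$ about*
$$Y+\theta T(s-p)-\theta^{-1}\log\big(\mathfrak a\sqrt{\epsilon(p)}\big).$$

*For the remaining parts, suppose that $u(sT,\cdot)$ has amplitude $c$ about $Y$, and put*
$$Y'=Y+\theta T(q-s)-\tfrac1{2\theta}\log(2\pi(q-p)T).$$

*(b) For $s'\in(s,q)$, $u(s'T,\cdot)$ has amplitude $c$ about $Y+\theta T(s'-s)$.*

*(c) If $q$ is a junction, then (3.1) holds at $q$, with $\tau_0=0$ and the same $c$, in the frame $\big(q,\ Y'-\theta^{-1}\log(\mathfrak a\sqrt{\epsilon(q)})\big)$.*

*(d) If $q=S$, then $1-u(ST,Y'+x)\to\mathbf E\exp(-cWe^{-\theta x})$.*

*Proof.* We use the following criterion.

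> **(M)** Suppose that $t_1=pT+o(T)$ and $\int v(t_1)\sim\int v(sT)\sim\mathfrak m_T$. Suppose also that all but $o(\mathfrak m_T)$ of the mass of $v(t_1)$ lies within $o(\sqrt T)$ of the origin. Then $\mathfrak m_T^{-1}T^{1/2}v(sT,T^{1/2}\cdot)$ is bounded and converges in $L^1$ to $g_{s-p}$.

Indeed, the conclusion holds for $g_{sT-t_1}*v(t_1)$. By (2.4), this function dominates $v(sT)$, and the two have asymptotically the same mass.

(a) Use the frame $(p,Y)$, and let $t$ be either $t_1=pT+T^{3/4}$ or $sT$. Reversing the Brownian path gives
$$\int K^\pm v(pT)=\int v(pT,y)\,P_y\big(B_{t'}+Th(p+t'/T)>\pm\ell\ \ \forall t'\le t-pT\big)\,dy.$$
By (2.2) and Lemma 2, this is asymptotic to
$$cT^{1/6}\int\psi_{\gamma(p)}H_{\gamma(p)}=\frac c{\mathfrak a\sqrt{\epsilon(p)}}.$$
The error in Lemma 1 has negligible integral over $|z|\le T$, and (2.4) controls the mass outside. So $\int v(t)$ has the same asymptotics. By (2.4), $v(t_1)$ is concentrated on the scale $T^{3/8}$. Apply (M) and the shift rule.

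(b) On $[s,s']$ we have $h\ge\delta$. By the lower bound in Lemma 1, only $o(1)$ mass is lost. By (2.4), $v(s'T)$ is therefore dominated by, and $L^1$-close to, $g_{(s'-s)T}*v(sT)$.

(c) Use the frame $(s,Y)$. By (2.4), $T^{1/2}v(qT)$ is bounded. Lemma 1 and Lemma 2(b), with $\eta(x)=h(q-x)$, give
$$T^{1/2}v(qT,T^{1/3}\xi)\to c\,g_{q-p}(0)\,H_{\gamma(q)}(\xi).$$
In the stated frame, $\hat v_0$ is therefore bounded and converges weakly to $c\,\mathfrak a\sqrt{\gamma(q)}\,H_{\gamma(q)}$. Apply Lemma 2(a).

(d) Use the frame $(S,Y')$. Then $v(sT,T^{1/2}\cdot)$ is bounded and converges in $L^1$ to $c\,g_{s-p}/g_{S-p}(0)$. Thus $v\le C$ on $[sT,ST]$. Also $(g_{t-sT}*v(sT))(z)\to c$, uniformly for $ST-t$ and $z$ in bounded sets.

For such $t$ and $z$, put $y=z+Th(t/T)$. Since $h'(S)<0$ and $h>0$ on $[s,S)$, for large $T$ we have
$$Th((t-t')/T)\ge Th(t/T)+\delta t'\qquad(0\le t'\le t-sT).$$
By (2.3), the total killing in the Feynman–Kac formula is at most $e^{-\theta y}\Xi$, where $\Xi=C\int_0^\infty e^{-\theta(B_{t'}-B_0+\delta t')}dt'$ is finite almost surely. Hence
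$$|v(t,z)-c|\le o(1)+\eta(y),\qquad\eta(y):=C\,E[1\wedge e^{-\theta y}\Xi].\tag{4.1}$$
The function $\eta$ does not depend on the bounded sets, and $\eta(y)\to0$ as $y\to\infty$.

For fixed $R$, the branching property gives
$$1-u(ST,Y'+x)=\mathbf E\prod_{i\in\mathcal N_R}\big(1-u(ST-TA(R/T),\ Y'+x-X_i(R))\big).$$
As $T\to\infty$, the system on $[0,R]$ converges to homogeneous BBM of variance $\sigma(0)^2$. The $i$-th factor is $1-e^{-\theta y_i}v$, where in the limit
$$\theta y_i=\theta x-\theta X_i(R)+\tfrac12(1+\theta^2\sigma(0)^2)R.$$
Thus $\sum_ie^{-\theta y_i}=e^{-\theta x}W_R$. As $R\to\infty$ we have $\min_iy_i\to\infty$, because the maximum has speed $\sigma(0)$ and $\theta\sigma(0)<1$. Insert (4.1), let $T\to\infty$, and then let $R\to\infty$. ∎

## 5. The initial layer

Call a measurable $u_0$ *admissible* if it is not almost everywhere zero and $0\le u_0(x)\le\min(1,Ce^{-\beta x})$ for some $\beta>\theta_0:=\theta(0)$. Let $u^0$ solve (2.1) with $\mu$ frozen at $\mu(0)$, and put
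$$v^0(t,z)=e^{\theta_0z+(\theta_0^2-\mu(0))t/2}\,u^0(t,\theta_0t+z).$$
Define
$$I(u_0)=\begin{cases}\lim_{t\to\infty}\int_0^\infty z\,v^0(t,z)\,dz,&\text{if }s=0\text{ lies in a contact interval},\\[2pt]\lim_{t\to\infty}\int_{\mathbb R}v^0(t,z)\,dz,&\text{otherwise.}\end{cases}\tag{5.1}$$

**Proposition 5.** *For admissible $u_0$, the limit (5.1) exists in $(0,\infty)$, and $I(u_0(\cdot-y))=e^{\theta_0y}I(u_0)$.*

*(a) In the contact case, (3.1) holds with $p=0$, $\tau_0=1$, $c=I(u_0)$ and $Y=\frac3{2\theta_0}\log\epsilon(0)$.*

*(b) If $(0,q)$ is a gap and $s\in(0,q)$, then $u(sT,\cdot)$ has amplitude $I(u_0)$ about $\theta_0Ts$.*

*Proof.* Use the frame $(0,0)$. On bounded time intervals, comparison with the linearized equation gives $v(t,z)\le Ce^{-\delta|z|}$. For fixed $t>0$, Gronwall's inequality gives $v(t,z)\to v^0(t,z)$.

(a) For $2\le t\le T^{2/3}$, repeat the upper bound of Lemma 1 on $[0,t]$ with $\ell$ replaced by $R\log t$. Choose $R$ so that the boundary values are at most $t^{-5}$. Between points at distances $y,y'$ from the barrier, the killed heat kernel is at most $Cyy't^{-3/2}$, and its mass is at most $Cyt^{-1/2}$. Absorbing logarithms, we get
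$$v(t,z)\le C(1+z)t^{-4/3}\quad(z\ge0),\qquad\int_{\mathbb R}v(t)\le Ct^{-1/3}.\tag{5.2}$$
In particular $k(u)\le Ce^{-\delta z}t^{-4/3}$ for $z\ge0$. The same bounds hold for $v^0$ at all $t\ge2$.

The first moment $J^0(t)=\int_0^\infty zv^0$ satisfies
$$\dot J^0=\tfrac12v^0(t,0)-\mu(0)\int_0^\infty z\,k(u^0)v^0 .$$
So $|\dot J^0|\le Ct^{-4/3}$ and $\dot J^0\ge-Ct^{-4/3}J^0$. The limit $I(u_0)$ therefore exists and is positive, and
$$|I(u_0)-J^0(t)|\le Ct^{-1/3}.\tag{5.3}$$
The translation formula follows because $\int v^0(t)\to0$.

Since $\dot\theta\le0$, we have $\frac d{dt}\int_0^\infty zv\le\frac12v(t,0)$. Hence $\int_0^\infty zv\le C$ up to time $T^{2/3}$. Apply Lemma 1 on $[T^{2/3}/2,T^{2/3}]$, bounding the killed kernel by $Cy/t$. With (5.2) this gives
$$\sup v(T^{2/3})\le CT^{-2/3}\int(z+\ell)_+\,v(T^{2/3}/2,z)\,dz+Ce^{-\delta\ell}\le CT^{-2/3}.\tag{5.4}$$

Let $\epsilon_0=\epsilon(0)$, $\chi(z)=\epsilon_0^{-1}\psi(\epsilon_0z)$ and $J(t)=e^{\alpha_1\epsilon_0^2t/2}\int_0^\infty\chi v$. Then
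$$e^{-\alpha_1\epsilon_0^2t/2}\dot J=\tfrac12v(t,0)-\mu\int_0^\infty k(u)\chi v+(\dot\theta(t)-\dot\theta(0))\int_0^\infty z\chi v .$$
We have $\chi\le C\min(z,T^{1/3})$, and $|\dot\theta(t)-\dot\theta(0)|\le CT^{-4/3}$ for $t\le T^{2/3}$. So $|\dot J|\le C(t^{-4/3}+T^{-1})$. For fixed $t$, $J(t)\to J^0(t)$. Therefore $J(T^{2/3})\to I(u_0)$.

The stated shift multiplies $v(T^{2/3})$ by $(1+o(1))\epsilon_0^{-3/2}$. It turns (5.4) and the limit of $J(T^{2/3})$ into the two conditions in (3.1).

(b) Here $v\le C$ by (2.4), and $Th(t/T)\ge\delta t$ for $t\le sT$. Reversing the path in the Feynman–Kac formula gives
$$\int v(t)=\int v(0,y)\,E_y\big[e^{-\int_0^t\mu k(u)}\big]\,dy.$$
The killing rate at time $t'$ is at most $Ce^{-\theta_0(B_{t'}+\delta t')}$, which is almost surely integrable on $[0,\infty)$. The same holds for $v^0$. So $I(u_0)$ exists and is positive, and the mass lost between times $t$ and $sT$ tends to $0$ as $t\to\infty$, uniformly in $T$. Consequently $\int v(\sqrt T)$ and $\int v(sT)$ both tend to $I(u_0)$. Apply (M). The translation formula is immediate. ∎

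## 6. Proofs of the theorems

Let $u_0$ be admissible. Start with Proposition 5, and apply Propositions 3 and 4 alternately on the finitely many intervals. The amplitude at $s$ is $I(u_0)^{\theta(s)/\theta(0)}$.

If the last interval is a gap, finish with Proposition 4(d). If it is a contact interval, then (3.3), (1.2) and $N=\kappa\theta\epsilon^{-3/2}$ give
$$1-u\big(ST,\ Y(S)+\tfrac3{2\theta}\log\epsilon+x\big)\to\mathbf E\exp(-c'We^{-\theta x}),$$
where $c'$ is the final amplitude.

It remains to add up the increments of the center. We have
$$|ds|=\sigma^2dr,\qquad\int_0^S\theta\,ds=\int_0^1\bar\sigma\,dr,\qquad|\theta'|=|\sigma'|/\sigma^4\ \text{ on }\mathcal C,$$
and a gap $G$ has $s$-length $\bar\sigma_G^2|G|$. The linear increments and (3.2) give the first three terms of (1.1). Proposition 5(a) and the preceding limit give the fourth. Proposition 4 gives the last two. Thus
$$1-u(ST,m_T+x)\to\mathbf E\exp\Big(-I(u_0)^{\bar\sigma(1)/\bar\sigma(0)}We^{-x/\bar\sigma(0)}\Big).\tag{6.1}$$

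**Proof of Theorem 1.** Take $u_0=\mathbf 1_{(-\infty,0)}$ in (6.1). ∎

**Proof of Theorem 2.** We first identify the decoration. For $\varphi\in C_c^+(\mathbb R)$, let $\mathcal I(\varphi)=I(1-e^{-\varphi(-\,\cdot)})$, with $\mathcal I(0)=0$.

By McKean's representation, the integral in (5.1) at finite $t$ is the Laplace exponent of a Poisson superposition of shifted homogeneous BBMs. Also $\mathcal I(a\varphi)\to0$ as $a\downarrow0$. In the contact case this follows from (5.3), which is uniform in $a\le1$. In the gap case it follows from $I\le\int v^0(0)$. These superpositions are therefore tight, and they converge to a point process with Laplace exponent $\mathcal I$.

By Proposition 5, translating this process by $y$ multiplies its Laplace exponent by $e^{\theta_0y}$. Every nonzero point process with this property is a decorated Poisson process with intensity proportional to $e^{-\theta_0x}dx$ [Mai]. Thus
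$$\mathcal I(\varphi)=C_*\int e^{-\theta_0x}\,\mathbf E\Big[1-e^{-\sum_{y\in\mathcal D}\varphi(x+y)}\Big]dx,\qquad\theta_0=1/\bar\sigma(1).\tag{6.2}$$

Now let $\varphi(x,\omega)\ge0$ be continuous and compactly supported in $x$, and constant in $\omega$ on the cells of a finite grid. By the branching property,
$$\mathbf E\exp\Big(-\sum_i\varphi(X_i(T)-x,\omega(i))\Big)=1-u(ST,x),$$
where $u$ is built as follows. For each $\omega$, solve (2.1) from $1-e^{-\varphi(-x,\omega)}$ up to time $(S-A(r_n))T$. Average over $\omega_n$. Solve on to time $(S-A(r_{n-1}))T$, average over $\omega_{n-1}$, and continue in this way.

All these averages are finite convex combinations. The centers in Propositions 3–5 do not depend on the data, and their increments are additive. Hence each averaging step averages the amplitudes, an identically zero solution having amplitude $0$. The final amplitude is $c_0$, where
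$$c_n(\omega)=\mathcal I(\varphi(\cdot,\omega))^{\nu_n},\qquad c_{j-1}=\Big(\int_0^1c_j\,d\omega_j\Big)^{\nu_{j-1}} .$$
As in (6.1), $1-u(ST,m_T)\to\mathbf Ee^{-c_0W}$. By the definition of the measures $\Lambda_j$,
$$\mathbf Ee^{-c_0W}=\mathbf E\exp\Big(-\int\mathcal I(\varphi(\cdot,\omega))\,\Lambda_n(d\omega)\Big).$$
By (6.2), this is the Laplace functional of the claimed limit.

Every function in $C_c^+(\mathbb R\times[0,1]^n)$ can be approximated uniformly from above and below by such $\varphi$, with supports in a fixed compact set. This proves vague convergence on $\mathbb R\times[0,1]^n$. Tightness of $M_T-m_T$ extends it to $(-\infty,\infty]\times[0,1]^n$. ∎

**Proof of Theorem 3.** Take $u_0(x)=1-\exp(-e^{-\beta x})$, so that $1-u(ST,x)=\mathbf E\exp(-e^{-\beta x}Z_T)$.

In case (i), $u_0$ is admissible. Then (6.1) is the claimed convergence of Laplace transforms, with $c_\beta=I(u_0)^{\bar\sigma(1)/\bar\sigma(0)}$.

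In case (ii), let $p=S-A(r_\beta)$, so that $\theta(p)=\beta$. On $[0,p]$ replace $\theta$ by $\beta$ and $h$ by
$$h_\beta(s)=\frac1{2\beta}\int_s^p(\mu-\beta^2).$$
Since $h\ge0$ and $h(p)=0$, we have $\int_s^p\mu\ge\int_s^p\theta^2>\beta^2(p-s)$ for $s<p$. So $h_\beta>0$ on $[0,p)$, and $h_\beta$ satisfies (2.2) at $p$. Equations (2.3) and (2.4) and Lemma 1 hold exactly as in a gap.

Use the frame $(p,Y)$ with
$$Y=\frac T{2\beta}\int_0^p(\mu+\beta^2)=\frac T{2\beta}\int_{r_\beta}^1(1+\beta^2\sigma^2).$$
Then $v(0,z)=e^{\beta y}u_0(y)$ with $y=z+Th_\beta(0)$. This is at most $1$, and it tends to $1$ for $z=O(\sqrt T)$. By Lemmas 1 and 2(b), $v(pT,T^{1/3}\xi)\to H_{\gamma(p)}(\xi)$ boundedly.

By Lemma 2(a), condition (3.1) holds with $\tau_0=0$, $c=1$ and center $Y-\beta^{-1}\log(\mathfrak a\sqrt{\epsilon(p)})$. Continuing over $[p,S]$ as before gives
$$1-u(ST,m_T(\beta)+x)\to\mathbf E\exp(-We^{-x/\bar\sigma(0)}),$$
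which is the claim. ∎

## 7. Regular profiles are generic

Call $A$ *degenerate* if, for some affine $l\ge A$, the function $l-A$ has one of the following:

* (a) a zero at which its first two derivatives vanish;
* (b) three zeros;
* (c) two zeros, one of which is an endpoint of $[0,1]$ at which its derivative vanishes.

*Nondegenerate profiles are regular.* Every gap with both endpoints in $(0,1)$ contains a zero of $A''$. Infinitely many gaps would therefore produce (a) at an accumulation point. Two gaps with a common endpoint produce (b), because $\bar A$ is $C^1$. On $\mathcal C$ we have $A''\le0$, and equality produces (a). Failure of the third regularity condition produces (c).

*Degeneracy is a closed condition.* Pass to a subsequence along which the lines and the zeros converge. If the zeros stay distinct, the same degeneracy persists. If two zeros merge, one of them is interior, so $(l-A)'$ vanishes there and also strictly between them. Rolle's theorem then gives (a) in the limit.

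*Nondegenerate profiles are dense.* Consider polynomials $A$ of degree at most $D\ge5$ with $A(0)=0$. Fix the positions of the zeros in one of (a)–(c), and suppose that $j$ of them are interior. Interior zeros are double, and an interior zero of type (a) forces $A''=A'''=0$. By Hermite interpolation, after eliminating $l$, each case imposes $j+1$ independent linear conditions on $A$. The positions have only $j$ free parameters, so the degenerate polynomials lie in a set of positive codimension. Polynomial functions $\sigma^2$ are dense in $C^2$, and the claim follows. ∎
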